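# The worst-case complexity of fictitious play in zero-sum games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fictitious play reaches duality gap ε in every n×n zero-sum game with payoffs in [−1,1] within $n^{O(\varepsilon^{-2/3})}$ rounds, under any tie-breaking rule. For fixed ε this is polynomial in n. The previous general bound, due to Robinson and Shapiro, is exponential in n. The exponent 2/3 is optimal: some games with $O(1/\varepsilon)$ strategies have runs that need $\exp(\Omega(\varepsilon^{-2/3}))$ rounds. We also show that the dimension-free worst-case rate of open-loop Frank–Wolfe for Lipschitz monotone variational inequalities is $\Theta(1/\log T)$.

## 1. Introduction

Let $A\in[-1,1]^{m\times n}$. In round $t=0,1,\dots$ of simultaneous *fictitious play* [3], the players choose
$$i_t\in\arg\max_i\sum_{u<t}A_{ij_u},\qquad j_t\in\arg\min_j\sum_{u<t}A_{i_uj}.$$
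Any such sequence, with ties broken arbitrarily, is a *run*. The duality gap of the empirical strategies is
$$\operatorname{gap}_T=\frac1T\Big(\max_i\sum_{u<T}A_{ij_u}-\min_j\sum_{u<T}A_{i_uj}\Big).$$
Let $\tau(n,\varepsilon)$ be the least T such that $\operatorname{gap}_t\le\varepsilon$ for all $t\ge T$, for every run in every such game with at most n strategies per player. How large is τ?

### Previous results

Robinson [9] proved convergence in 1951. Her argument gives the rate $O(T^{-1/(m+n-2)})$ (Shapiro [10]), that is, $\tau(n,\varepsilon)\le(1/\varepsilon)^{O(n)}$ for small ε. To my knowledge this has remained the best general upper bound; see the recent accounts in [2, 6]. Faster rates are known for special classes, such as diagonal games with fixed tie-breaking [1].

Karlin conjectured the rate $O(T^{-1/2})$. Daskalakis and Pan [4] refuted this with runs of rate $T^{-1/n}$, using adversarial tie-breaking. Wang [11] obtained $T^{-1/3}$ with no ties after the first round. Abernethy, Lazarsfeld and Wibisono [2] extended this to $T^{-1/k}$ with $O(k^2)$ strategies. These lower bounds concern a fixed game as $T\to\infty$, with game-dependent constants. They leave open whether a fixed accuracy can require exponentially many rounds in n.

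### New results

Below, c and C denote positive absolute constants.

**Theorem 1.** For every $A\in[-1,1]^{m\times n}$, every run and every $T\ge2$,
$$\operatorname{gap}_T\le C\left(\frac{\log(2mn)}{\log T}\right)^{3/2}.$$

**Theorem 2.** For every integer $k\ge1$ there is a game with payoffs in $[-1,1]$ and at most $Ck^{3/2}$ strategies per player, together with a run, such that
$$\operatorname{gap}_t\ge c\,k^{-3/2}\qquad\text{for all }1\le t\le2^k.$$

Consequently, for all sufficiently small ε and all $n\ge C/\varepsilon$,
$$\exp\big(c\,\varepsilon^{-2/3}\big)\le\tau(n,\varepsilon)\le\exp\big(C\,\varepsilon^{-2/3}\log n\big).$$
In particular, no bound of the form $(\log n)^{O(1)}/(\log T)^{\beta}$ holds with $\beta>3/2$. For fixed $\varepsilon\le1$ we get $\tau(n,\varepsilon)=n^{\Theta(1)}$. The lower bound here comes from $A_{ij}=\operatorname{sign}(i-j)$, where both players may play $1,2,3,\dots$ and the gap equals 2 for $t<n$.

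Theorem 2, like [4], chooses how ties are broken. I do not determine the optimal dependence on $\log n$ in the exponent. For a fixed game and $T\to\infty$, Shapiro's bound remains stronger than Theorem 1.

Fictitious play is a case of the Frank–Wolfe method for variational inequalities. Let $\mathcal C\subset\mathbb R^d$ be compact and convex, with Euclidean diameter at most D. Let $F:\mathcal C\to\mathbb R^d$ be L-Lipschitz and *monotone*, meaning $\langle F(x)-F(y),x-y\rangle\ge0$. The method and its gap are
$$s_t\in\arg\min_{s\in\mathcal C}\langle F(x_t),s\rangle,\qquad x_{t+1}=x_t+\eta_t(s_t-x_t),\qquad V(x)=\max_{s\in\mathcal C}\langle F(x),x-s\rangle .$$
Hough [7] proved that $V(x_t)\to0$ for $C^1$ operators and vanishing nonsummable steps. He obtained rates on strongly convex sets and left the rate on general sets open. Other known rates require extra structure, such as strong convex-concavity [5], or a polytope and a coercive Jacobian [6].

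**Theorem 3.**

(a) Fix $\ell\ge1$ and let $\eta_t=\ell/(t+\ell)$. Then $V(x_T)\le C_\ell LD^2/\log T$ for all $T\ge2$, where $C_\ell$ depends only on ℓ.

(b) For every $T\ge2$ there are an instance with $L=1$, $D=2$ and a starting point $x_0$ with the following property. Every sequence with $x_{t+1}\in\operatorname{conv}\{x_0,s_0,\dots,s_t\}$, under any tie-breaking, satisfies $V(x_t)\ge1/(2\lceil\log_2(T+2)\rceil)$ for all $t\le T$.

Thus open-loop steps are optimal, up to a constant factor, among all step-size rules, including adaptive and fully corrective ones.

### Method and credit

The step sizes in Theorem 3(a) are those in the treatment of open-loop Frank–Wolfe by Wirth, Kerdreux and Pokutta [12]. They give up descent at each step and exploit the fact that the weights of the oracle answers are fixed in advance. For kernel herding, where $\eta_t=1/(t+1)$, they split the trajectory into dyadic blocks of equally weighted answers.

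We also use dyadic blocks, in a setting where there is no objective function. The unnormalized gap can grow only if the empirical distributions of neighbouring blocks differ at many scales. Entropy limits how often that can happen.

Telescoping entropy across scales is the familiar increment argument from regularity lemmas. The lower bound borrows two devices from Wang [11]: a rock–paper–scissors arrangement of blocks, and setup strategies that create initial scores. The only nontrivial result used without proof is Hilbert's inequality, in Section 4.

## 2. Proof of Theorem 1

### 2.1 Symmetrization

Let B be an antisymmetric matrix indexed by a finite set $\mathcal A$. For a sequence $a_0,a_1,\dots$ in $\mathcal A$, define the *scores* and their maximum by
$$G_t(a)=\sum_{u<t}B(a,a_u),\qquad U_t=\max_aG_t(a).$$
Call the sequence *greedy* if $G_t(a_t)=U_t$ for all t.

Given a run, use von Neumann's symmetrization:
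$$\mathcal A=[m]\times[n],\qquad B\big((i,j),(i',j')\big)=\tfrac12(A_{ij'}-A_{i'j}).$$
Then $|B|\le1$ entrywise, the sequence $a_t=(i_t,j_t)$ is greedy, and $\operatorname{gap}_T=2U_T/T$. Put $\Lambda=1+\ln|\mathcal A|$.

Since $B(a_t,a_t)=0$, we have $0\le U_{t+1}-U_t\le1$. For $p\le t\le q$, greediness gives
$$\sum_{p\le u<t}B(a_t,a_u)\ge U_t-U_p\ge0,\qquad \sum_{t\le u<q}B(a_t,a_u)\le U_q-U_t. \tag{1}$$

### 2.2 Inequalities for one block

For an integer interval $I=[p,p+h)$, let $\mu_I=h^{-1}\sum_{t\in I}e_{a_t}$ be its empirical distribution. Let $H(I)\le\Lambda$ be the entropy of $\mu_I$. Define
$$\rho(I)=\frac{U_{p+h}-U_p}{h},\qquad \alpha(I)=\frac1{h^2}\sum_{\substack{u,t\in I\\u<t}}B(a_t,a_u),$$
$$\omega(I)=\frac1h\max_{p\le t\le p+h}\Big\|\sum_{p\le u<t}(e_{a_u}-\mu_I)\Big\|_1 .$$
We have $\rho,\alpha\in[0,1]$, using (1), and $\omega\in[0,2]$. When h is even, let $I',I''$ be the left and right halves of I, and define $\chi(I)\in[0,1]$ by
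$$\chi(I)^2=\sum_{a:\,\mu_I(a)>0}\frac{(\mu_{I''}(a)-\mu_I(a))^2}{\mu_I(a)} .$$

**Lemma 4.** Let h be even, $p\ge h$, and $\hat I=[p-h,p+3h)$. Then:

(a) $\chi(I)^2\le2H(I)-H(I')-H(I'')$.

(b) $\omega(I)^2\le\frac34\chi(I)^2+\frac38\big(\omega(I')^2+\omega(I'')^2\big)$.

(c) $\rho(I)\le4\alpha([p,p+2h))$.

(d) $\alpha(I)\le\frac14\big(\alpha(I')+\alpha(I'')\big)+3\chi(I)\sqrt{\big(\alpha(I)+\rho(I)\big)\big(\omega(\hat I)+\rho(\hat I)\big)}$.

*Proof.* Write $\mu,\mu',\mu''$ for the distributions of $I,I',I''$. Thus $\mu'+\mu''=2\mu$.

(a) Write $\mu''(a)=(1+z_a)\mu(a)$ with $|z_a|\le1$. The right side equals
$$\sum_a\mu(a)\big[(1+z_a)\ln(1+z_a)+(1-z_a)\ln(1-z_a)\big].$$
The bracket is at least $z_a^2$.

(b) By Cauchy–Schwarz, $\|\mu'-\mu\|_1=\|\mu''-\mu\|_1\le\chi(I)$. In the definition of ω, each prefix sum is the negative of the complementary suffix sum. Using prefixes in $I'$ and suffixes in $I''$ gives
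$$\omega(I)\le\tfrac12\chi(I)+\tfrac12\max\{\omega(I'),\omega(I'')\}.$$
Now apply $(x+y)^2\le3x^2+\frac32y^2$.

(c) By (1),
$$4h^2\alpha([p,p+2h))\ge\sum_{t=p+h}^{p+2h-1}(U_t-U_p)\ge h^2\rho(I).$$

(d) Put $f=B\mu$. Antisymmetry gives $\langle\mu,f\rangle=0$ and $\langle\mu'',B\mu'\rangle=2\langle\mu''-\mu,f\rangle$. Hence
$$\alpha(I)-\tfrac14\big(\alpha(I')+\alpha(I'')\big)=\tfrac14\langle\mu'',B\mu'\rangle\le\tfrac12\chi(I)\Big(\sum_a\mu(a)f(a)^2\Big)^{1/2}. \tag{2}$$
We bound f first in mean and then uniformly on the support of μ.

For $t\in I$, (1) gives
$$hf(a_t)\le\sum_{p\le u<t}B(a_t,a_u)+h\rho(I),$$
and the right side is nonnegative. Averaging over t shows that the positive part of f has μ-mean at most $\alpha(I)+\rho(I)$. Since f has μ-mean zero,
$$\sum_a\mu(a)|f(a)|\le2\big(\alpha(I)+\rho(I)\big). \tag{3}$$

Next, let $J\subset\hat I$ be any interval of length h. The vector $h(\mu_J-\mu_{\hat I})$ is a difference of two prefix sums for $\hat I$, so $\|\mu_J-\mu_{\hat I}\|_1\le8\omega(\hat I)$. This also applies to $J=I$. Therefore $\|B\mu_J-f\|_\infty\le16\omega(\hat I)$.

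Fix $t\in I$ and use (1). For $J=[t-h,t)$ we have $(B\mu_J)(a_t)\ge0$. For $J=[t,t+h)$ we have $(B\mu_J)(a_t)\le\rho(J)\le4\rho(\hat I)$. Thus
$$|f(a_t)|\le16\big(\omega(\hat I)+\rho(\hat I)\big). \tag{4}$$
Substitute the product of (3) and (4) into (2), and note that $\sqrt{32}/2<3$. ∎

### 2.3 Summing over scales

Fix integers $r\ge1$ and $p_0\ge0$, and put $p_1=p_0+4^r$. For a function g of intervals, write
$$\langle g\rangle_k=16^{-r}\sum_{p=p_1}^{p_1+16^r-1}g\big([p,p+2^k)\big).$$

**Lemma 5.** $\sum_{k=1}^{2r}\langle\rho^{2/3}\rangle_k\le C_0\Lambda$ for an absolute constant $C_0$.

*Proof.* All sums run over $1\le k\le2r$, so Lemma 4 applies to every interval being averaged. Shifting the range of p by at most $4^r$ changes $\langle g\rangle_k$ by $O(4^{-r}\sup|g|)$. Summed over k, these errors are $O(\Lambda)$ for entropy and $O(1)$ for the other quantities. Boundary terms in $\rho,\alpha,\omega$ at scales $0$, $2r+1$ and $2r+2$ are also $O(1)$.

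Averaging (a) and telescoping gives
$$\sum_k\langle\chi^2\rangle_k=O(\Lambda).$$
Averaging (b) gives $\langle\omega^2\rangle_k\le\frac34\langle\chi^2\rangle_k+\frac34\langle\omega^2\rangle_{k-1}+O(4^{-r})$. Hence
$$\sum_k\langle\omega^2\rangle_k=O(\Lambda).$$
Set $S=\Lambda+\sum_k\langle\alpha^{2/3}\rangle_k$. By (c),
$$\sum_k\langle\rho^2\rangle_k\le\sum_k\langle\rho^{2/3}\rangle_k=O(S). \tag{5}$$

Raise (d) to the power 2/3, using subadditivity of $x\mapsto x^{2/3}$. Then average and sum over k. The two halves contribute
$$2^{-1/3}\sum_k\langle\alpha^{2/3}\rangle_{k-1}+O(1).$$
This can be absorbed on the left because $2^{-1/3}<1$. By Hölder's inequality with exponents 3, 2, 6, the remaining term is at most a constant times
$$\Big(\sum_k\langle\chi^2\rangle_k\Big)^{1/3}\Big(\sum_k\langle(\alpha+\rho)^{2/3}\rangle_k\Big)^{1/2}\Big(1+\sum_k\langle(\omega+\rho)^2\rangle_{k+2}\Big)^{1/6}=O(\Lambda^{1/3}S^{2/3}).$$
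Thus $S=O(\Lambda+\Lambda^{1/3}S^{2/3})$, which forces $S=O(\Lambda)$. Now apply (5). ∎

### 2.4 Bootstrapping

Let $\varepsilon_r$ be the supremum of $\rho(I)$ over all intervals of length $2^r$. An interval of length $2^k$ with $k\ge r$ splits into such intervals, so it also has $\rho\le\varepsilon_r$. For $r\le k\le2r$ it follows that
$$\langle\rho\rangle_k\le\varepsilon_r^{1/3}\langle\rho^{2/3}\rangle_k.$$
On the other hand, exchanging sums and using $0\le U_{t+1}-U_t\le1$ gives
$$\langle\rho\rangle_k=2^{-k}\sum_{0\le j<2^k}\rho\big([p_1+j,\,p_1+j+16^r)\big)\ge\rho\big([p_0,p_0+16^r)\big)-2\cdot4^{-r}.$$
Average over $r\le k\le2r$, apply Lemma 5, and take the supremum over $p_0$. We obtain
$$\varepsilon_{4r}\le C_0\frac{\Lambda}{r}\,\varepsilon_r^{1/3}+2\cdot4^{-r}.$$

Choose $C_1\ge1$ with $8(C_0C_1^{1/3}+2)\le C_1$. Since $\varepsilon_1\le1$ and $4^{-r}\le(\Lambda/r)^{3/2}$, induction gives
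$$\varepsilon_r\le C_1(\Lambda/r)^{3/2}\qquad(r=1,4,16,\dots).$$
Given $T\ge2$, take the largest such r with $2^r\le T$. Then $r>\frac14\log_2T$, and
$$U_T\le\lceil T/2^r\rceil\,2^r\varepsilon_r\le2T\varepsilon_r.$$
This proves Theorem 1. ∎

## 3. Proof of Theorem 2

We first build a counter with k levels that runs for more than $2^k$ cycles. We then implement one cycle with $O(k^{3/2})$ plays and bounded payoffs. Finally we arrange the plays into a greedy sequence whose maximum score gains a constant in each cycle.

### 3.1 A counter

**Lemma 6.** There is an absolute integer constant $C_2\ge1$ such that, for every k, the following objects exist in dimension $12k$:

- an integer matrix K whose absolute row and column sums are at most $C_2$;
- 0/1 vectors w and $D_4$;
- 0/1 vectors $\xi_t$ for $4\le t<2^{k+2}$, each with k ones and with $\langle w,\xi_t\rangle=1$.

Moreover, the vectors defined by $D'_4=0$ and
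$$D_{t+1}=D_t+w-K\xi_t,\qquad D'_{t+1}=D'_t+K^\top\xi_t$$
are nonnegative and satisfy $\langle\xi_t,D_t\rangle=\langle\xi_t,D'_{t+1}\rangle=0$.

*Proof.* For an integer $a\ge0$, define its *label* by $[a]=a$ if $a<8$ and $[a]=8+(a\bmod4)$ otherwise. Call a function of two nonnegative integers *regular* if it depends only on their labels.

Let $\nu(a,b)=2$ if $a,b\ge4$ and $a+b$ is odd, and let $\nu(a,b)=0$ otherwise. This function is regular. It remains regular when either argument, or both, is replaced by its half rounded down.

*A flow.* Join $(0,1),(1,2),(2,3),(0,3)$ to $(4,6),(4,7),(5,6),(5,7)$, respectively, by lattice paths that increase one coordinate by 1 at each step and stay in the band $1\le b-a\le3$. Such paths exist. While both coordinates still need to increase, at least one of the two moves stays in the band. Afterwards $b-a$ moves monotonically to its final value.

Add the mirror images under $(a,b)\mapsto(b,a)$. Consider all translates of these eight paths by $(4u,4v)$ with integers $u,v\ge1$. Each point with $\nu(a,b)=2$ is the start of exactly one translate. Each point with $\nu(\lfloor a/2\rfloor,\lfloor b/2\rfloor)=2$ is the end of exactly one. There are no other starts or ends, and no translate visits a point with $a\equiv b\pmod4$.

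Let $\varphi(a,b)$ be twice the number of translates that step from $(a,b-1)$ to $(a,b)$. Let $\psi(a,b)$ be twice the number that step from $(a-1,b)$ to $(a,b)$. The eight original paths lie in $[0,7]^2$, so φ and ψ are bounded and regular. Also $\varphi(a,b)=0$ for $b\le4$, and $\psi(a,b)=0$ for $a\le4$. Avoidance of the diagonal gives
$$\varphi(a,a)=\varphi(a,a+1)=\psi(a,a)=\psi(a+1,a)=0. \tag{6}$$
Define the regular functions
$$P(a,b)=\varphi(a,b+1)-\varphi(a,b),\qquad Q(a,b)=\psi(a+1,b)-\psi(a,b).$$
Counting outgoing minus incoming steps gives
$$P(a,b)+Q(a,b)=\nu(a,b)-\nu(\lfloor a/2\rfloor,\lfloor b/2\rfloor). \tag{7}$$

*The matrix.* Index coordinates by $(j,a)$ with $0\le j<k$ and $0\le a<12$. Put $t_j=\lfloor t/2^j\rfloor$ and $\xi_t=\sum_{j<k}e_{(j,[t_j])}$. Let w indicate the coordinates with $j=0$. Let $D_4$ indicate those with $j=0$ and a odd. Define
$$K_{(j,a),(j,b)}=\nu(a,b)-P(a,b),\qquad K_{(j+1,a),(j,b)}=-\nu(a,\lfloor b/2\rfloor),$$
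with all other entries zero. The absolute row and column sums are bounded independently of k.

By regularity and (7),
$$(K\xi_t)_{(j,a)}=-P(a,t_j)+\mathbf 1_{j=0}\,\nu(a,t),\qquad (K^\top\xi_t)_{(j,b)}=Q(t_j,b).$$
For $j=k-1$, the second identity uses $t_k<4$.

*Verification.* If $t=2^jb+s$ with $0\le s\le2^j$, telescoping gives
$$\sum_{4\le u<t}P(a,u_j)=(2^j-s)\varphi(a,b)+s\,\varphi(a,b+1).$$
This is nonnegative, and by (6) it vanishes for $a=[b]$. For $j\ge1$ it equals $D_t(j,a)$.

For $j=0$, the coordinate $D_t(0,a)$ has the additional term
$$\mathbf 1_{a\text{ odd}}+\sum_{4\le u<t}\big(1-\nu(a,u)\big).$$
This term is nonnegative for $a<4$. For $a\ge4$ it equals $\mathbf 1_{a+t\text{ odd}}$, which vanishes at $a=[t]$. Hence $D_t\ge0$ and $\langle\xi_t,D_t\rangle=0$.

Similarly, write $t+1=2^jt_j+s$ with $1\le s\le2^j$. Then
$$D'_{t+1}(j,b)=(2^j-s)\psi(t_j,b)+s\,\psi(t_j+1,b).$$
This is nonnegative, and by (6) it vanishes at $b=[t_j]$. ∎

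### 3.2 Implementation with bounded payoffs

Choose a power of four q with $12k\le q<48k$. Pad the objects of Lemma 6 with zeros to dimension q. The matrix
$$\frac12\begin{pmatrix}-1&-1&-1&-1\\1&-1&-1&1\\1&1&-1&-1\\1&-1&1&-1\end{pmatrix}$$
is orthogonal, and its sum with its transpose is $-I$. Its square therefore equals its transpose. A tensor power gives an orthogonal $q\times q$ matrix Ω with entries $\pm q^{-1/2}$ and $(\Omega^\top)^2=\Omega$.

Let
$$\Sigma=\{(e_i,0)\}_{i\le q}\cup\{(0,\pm e_i)\}_{i\le q}\cup\{(0,0)\}\subset\mathbb R^q\times\mathbb R^q,\qquad M=(1+C_2)q^{3/2}.$$
The two vectors
$$\sqrt q\,(\xi_t,-\Omega\xi_t),\qquad \sqrt q\,(\xi_t,\Omega^\top K\xi_t)$$
are integral and have nonnegative first components. Since $\|K\|_{2\to2}\le C_2$, their $\ell_1$ norms are at most $k\sqrt q+C_2q\sqrt k\le M$. They are therefore the sums of multisets $X_t$ and $Y_t$, respectively, each consisting of exactly M elements of Σ. We pad with $(0,0)$ as needed. An element $(e_i,0)$ occurs in these multisets only if i is in the support of $\xi_t$.

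For $a=(x,u)$ and $b=(y,v)$ in Σ, put
$$\Gamma(a,b)=x^\top\Omega v-u^\top\Omega Ky+u^\top\Omega^\top v.$$
At most one of the three terms is nonzero, so $|\Gamma|\le C_2/\sqrt q$. Bilinearity and $(\Omega^\top)^2=\Omega$ give
$$\sum_{b\in Y_t}\Gamma(a,b)=\sqrt q\,x^\top K\xi_t,\qquad \sum_{a\in X_t}\Gamma(a,b)=\sqrt q\,\xi_t^\top Ky.$$

Set
$$\gamma=\frac1{2(1+C_2)},\qquad \kappa=\gamma q,\qquad g=\frac{\gamma}{3(1+C_2)},$$
$$E(a,b)=\gamma\left[\sqrt q\,\Gamma(a,b)+\frac qM\Big(\frac{\sqrt q}{M}-\langle w,x\rangle\Big)\right].$$
Then $|E|\le\frac12$, and $g\in(0,\frac1{24}]$ is an absolute constant. Using $\langle w,\xi_t\rangle=1$, we obtain
$$\sum_{b\in Y_t}E(a,b)=3g-\kappa\langle x,D_{t+1}-D_t\rangle,\qquad \sum_{a\in X_t}E(a,b)=\kappa\langle y,D'_{t+1}-D'_t\rangle. \tag{8}$$

### 3.3 The game and the run

The *main strategies* consist of two disjoint copies $R,R'$ of Σ and one further strategy z. Define an antisymmetric matrix B that vanishes within R and within $R'$, and satisfies
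$$B(a,b)=E(a,b)-1-\frac{2g}M,\qquad B(z,b)=1+\frac gM,\qquad B(a,z)=1$$
for $a\in R$ and $b\in R'$.

For $4\le t<2^{k+2}$, *cycle t* has three phases. First play $X_t$ in R, then play $Y_t$ in $R'$, then play z exactly M times. The order within each multiset is arbitrary.

Put $W=3M$ and $\lambda_t=W+g(t-4)$. Suppose the scores at the start of cycle t are as in the first row below. Then (8) gives the other rows.

| Time | $a=(x,u)\in R$ | $b=(y,v)\in R'$ | $z$ |
|---|---|---|---|
| Start | $\lambda_t-\kappa\langle x,D_t\rangle$ | $\lambda_t-M-2g-\kappa\langle y,D'_t\rangle$ | $\lambda_t-g$ |
| After phase 1 | $\lambda_t-\kappa\langle x,D_t\rangle$ | $\lambda_t-\kappa\langle y,D'_{t+1}\rangle$ | $\lambda_t-g-M$ |
| After phase 2 | $\lambda_{t+1}-M-\kappa\langle x,D_{t+1}\rangle$ | $\lambda_t-\kappa\langle y,D'_{t+1}\rangle$ | $\lambda_t$ |
| After phase 3 | $\lambda_{t+1}-\kappa\langle x,D_{t+1}\rangle$ | $\lambda_{t+1}-M-2g-\kappa\langle y,D'_{t+1}\rangle$ | $\lambda_{t+1}-g$ |

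The last row is the first row for cycle $t+1$. By Lemma 6, every strategy played during cycle t has score exactly $\lambda_t$ when it is played. Since $D_t$ and $D'_t$ are always nonnegative, no main strategy has a larger score at that moment:

- In phase 1, the scores in R are constant and the score of z decreases. The scores in $R'$ increase at every step and finish at most at $\lambda_t$.
- In phase 2, the scores in $R'$ are constant and those in R decrease. The score of z increases to $\lambda_t$.
- In phase 3, the scores in $R'$ decrease. Before each play, the scores in R are at most $\lambda_{t+1}-1<\lambda_t$.

It remains to create the starting scores of cycle 4. Denote them by $G^\circ(a)$; they lie in $[0,W]$. Add *setup strategies* $p_1,\dots,p_W$, with
$$B(p_i,p_j)=\operatorname{sign}(i-j),\qquad B(a,p_j)=-B(p_j,a)=G^\circ(a)/W$$
for every main strategy a.

Starting from zero scores, play $p_1,\dots,p_W$ in order. After $s<W$ plays, all scores are at most s and $p_{s+1}$ has score s. These plays are therefore greedy. After W plays, the main scores equal $G^\circ$ and the setup scores are at most W. The setup scores never increase again. Hence the setup followed by all the cycles is a greedy sequence, of length greater than $2^k$.

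Let both players follow this sequence in the game $A=B/2$, whose entries lie in $[-1,1]$. By antisymmetry this is a run of fictitious play, and $\operatorname{gap}_s=U_s/s$. For $1\le s<W$ the gap is 1. At any time s during cycle t,
$$\operatorname{gap}_s\ge\frac{W+g(t-4)}{2W+3M(t-4)}\ge\frac g{3M}\ge c\,k^{-3/2}.$$
The number of strategies is $6q+3+W=O(k^{3/2})$. This proves Theorem 2. ∎

## 4. Proof of Theorem 3

### 4.1 Upper bound

By scaling, assume $L=D=1$. We use Hilbert's inequality [8, Theorem 294]: for finite sequences of vectors,
$$\Big|\sum_{u\ne t}\frac{\langle g_u,d_t\rangle}{t-u}\Big|\le\pi\Big(\sum_u\|g_u\|^2\Big)^{1/2}\Big(\sum_t\|d_t\|^2\Big)^{1/2}.$$
The vector form follows from the scalar form by summing over coordinates and applying Cauchy–Schwarz.

**Lemma 7.** Let $a,N\ge1$, $\eta=\eta_a$ and $H_N=\sum_{j=1}^N1/j$. Then
$$V(x_{a+N})\le V(x_a)\prod_{t=a}^{a+N-1}(1-\eta_t)+\frac{7N\eta}{H_N}+4N^2\eta^2.$$

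*Proof.* Relabel time so that the block starts at 0. For $0\le t\le N$, put
$$F_t=F(x_t),\qquad d_t=x_{t+1}-x_t,\qquad g_t=F(x_{t+1})-F(x_t).$$
Then $\|g_t\|\le\|d_t\|\le\eta$. The step-size formula gives $0\le\eta-\eta_t\le N\eta^2$, and hence
$$\|d_t/\eta-(s_t-x_0)\|\le2N\eta. \tag{9}$$

*Step 1: a bilinear estimate.* Define $\phi(0)=2$ and $\phi(h)=1/h$ for $h\ge1$. This sequence is convex and decreases to zero. Therefore
$$\phi(h)=\sum_{j\ge1}c_j(j-h)_+,\qquad c_j=\phi(j-1)-2\phi(j)+\phi(j+1)\ge0,$$
as in Pólya's criterion. The number $(j-|t-u|)_+$ counts the integer intervals of length j that contain both t and u. For every interval $J\subset[0,N]$, monotonicity gives $\langle\sum_Jg_u,\sum_Jd_t\rangle\ge0$. It follows that
$$\sum_{0\le u,t\le N}\phi(|t-u|)\langle g_u,d_t\rangle\ge0.$$
The diagonal terms contribute at most $2(N+1)\eta^2$. For $u\ne t$,
$$\frac{\mathbf 1_{u<t}}{t-u}=\frac1{2|t-u|}+\frac1{2(t-u)}.$$
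Combining these facts with Hilbert's inequality yields
$$\sum_{0\le u<t\le N}\frac{\langle g_u,d_t\rangle}{t-u}\ge-\Big(1+\frac\pi2\Big)(N+1)\eta^2\ge-6N\eta^2. \tag{10}$$

*Step 2: optimality of the oracle.* Put
$$P_t=\max_{s\in\mathcal C}\langle F_t,x_0-s\rangle=\langle F_t,x_0-s_t\rangle.$$
Then $P_0=V(x_0)$ and $|P_{t+1}-P_t|\le\eta$. For $r<t$, the inequality $P_r\ge\langle F_r,x_0-s_t\rangle$ gives
$$\sum_{u=r}^{t-1}\big(P_{u+1}-P_u+\langle g_u,s_t-x_0\rangle\big)\le0.$$
The weights $1/(t-u)$ are positive and increasing in u. So the sum over $0\le u<t$ with these weights is a nonnegative combination of the sums above, and is also nonpositive. Sum over $1\le t\le N$ and use (9) and (10):
$$\sum_{u<N}H_{N-u}(P_{u+1}-P_u)\le6N\eta+2N^2\eta^2H_N.$$
Since $\sum_{u<N}(H_N-H_{N-u})=N-H_N\le N$, we conclude that
$$P_N-P_0\le7N\eta/H_N+2N^2\eta^2. \tag{11}$$

*Step 3: contraction.* Let $\Pi_t=\prod_{u<t}(1-\eta_u)$. Then $x_t\in\Pi_tx_0+(1-\Pi_t)\mathcal C$, so $\langle F_0,x_t-s_0\rangle\ge\Pi_tV(x_0)$. By optimality of $s_t$ and Lipschitz continuity,
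$$\langle F_N,s_t-x_t\rangle\le\langle F_t,s_0-x_t\rangle+N\eta\le-\Pi_tV(x_0)+2N\eta.$$
Multiplying by $\eta_t$ and summing over $t<N$ gives
$$\langle F_N,x_N-x_0\rangle\le-(1-\Pi_N)V(x_0)+2N^2\eta^2.$$
Add (11) and use $V(x_N)=P_N+\langle F_N,x_N-x_0\rangle$. ∎

Return to the original time indices. Put
$$Z_t=\prod_{1\le u<t}(1-\eta_u)^{-1}=\prod_{1\le u<t}(1+\ell/u)=\Theta_\ell(t^\ell).$$
For $b\ge2$, apply Lemma 7 with $N=\lfloor\sqrt b\rfloor$ and $a=b-N\ge b/2$. Since $\eta_a\le2\ell/b$ and $H_N\ge\frac12\ln b$, we get
$$Z_bV(x_b)\le Z_aV(x_a)+O_\ell\Big(\sum_{a<t\le b}\frac{t^{\ell-1}}{\log t}\Big).$$
Iterate this from $b=T$ down to time 1. Because $x_1=s_0$, optimality of $s_0$ and Lipschitz continuity give $V(x_1)\le1$. Thus $Z_TV(x_T)=O_\ell(T^\ell/\log T)$, which proves (a).

### 4.2 Lower bound

We combine a chain argument in the style of Nemirovski and Yudin with the standard binary-tree factorization of the order relation.

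Let $k=\lceil\log_2(T+2)\rceil$. Number the leaves of a complete binary tree of depth k from left to right by $0,\dots,2^k-1$. Let $u_i$ and $w_i$ be the indicator vectors of the internal nodes at which the path to leaf i turns right and left, respectively. Then
$$\langle u_i,w_j\rangle=\mathbf 1_{i>j},\qquad \|u_i\|^2+\|w_i\|^2=k.$$
Put $\delta=2^{-k-1}/k$ and
$$v_i=\big(u_i/\sqrt k,\ w_i/\sqrt k,\ \delta i\big),\qquad \mathcal C=\operatorname{conv}\{v_i\},\qquad F(u,w,z)=(-w,u,1),\qquad x_0=v_0.$$
The linear part of F is antisymmetric with norm 1, so F is monotone and 1-Lipschitz. The diameter of $\mathcal C$ is at most $\sqrt{2+1/4}<2$.

Let $t\le T$ and $x\in\operatorname{conv}\{v_0,\dots,v_t\}$. For every $i>t$,
$$\langle F(x),v_i\rangle=-1/k+\delta i.$$
This is strictly increasing in i. Hence every minimizer of $\langle F(x),\cdot\rangle$ over $\mathcal C$ lies in $\operatorname{conv}\{v_0,\dots,v_{t+1}\}$. By induction, $x_t\in\operatorname{conv}\{v_0,\dots,v_t\}$ for all $t\le T$.

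Finally, $\langle F(x_t),x_t\rangle$ equals the last coordinate of $x_t$, which is nonnegative. Therefore
$$V(x_t)\ge\langle F(x_t),x_t-v_{t+1}\rangle\ge\frac1k-\delta(t+1)\ge\frac1{2k}.$$
This proves (b). ∎
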